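\documentclass[11pt,reqno]{amsart}
\usepackage[margin=37mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\CC}{\mathbb C}
\newcommand{\VV}{\mathbb V}
\newcommand{\g}{\mathfrak g}
\newcommand{\gt}{\widetilde{\mathfrak g}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\ox}{\otimes}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\vac}{|0\rangle}
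\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The Feigin--Frenkel centre in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the Feigin--Frenkel theorem for higher Kac--Moody algebras in two complex variables. For each classical simple Lie algebra $\g$ we find a critical level for $\g\oplus\CC$, at which all the trace invariants of $\g$ lift to Segal--Sugawara vectors. The critical level solves a nonlinear equation, and it is not zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and overview}

This paper concerns the centre of the vacuum module at the critical level, for current algebras in two variables. We begin with the theorem in one variable.

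\subsection{}
Let $\g$ be a finite-dimensional simple Lie algebra over $\CC$. The vacuum module over the affine algebra $\widehat\g$ is a deformation of $\Sym(\g\ox z^{-1}\CC[z^{-1}])$. Each invariant polynomial of $\g$ gives a $\g[z]$-invariant of this symmetric algebra. Feigin and Frenkel \cite{FF92,Fre07} proved that these invariants survive the deformation exactly when the level is minus one half of the Killing form. Their lifts, the Segal--Sugawara vectors, generate the centre of the vacuum module and produce the higher Gaudin Hamiltonians \cite{FFR}. The main tool in the proof is the Wakimoto realization \cite{FF90}.

\subsection{}
With Gaudin models of affine type in mind, Young \cite{Y} constructed an analogue of that realization for double loop algebras. His homomorphism exists at level zero, which led him to suggest that zero is the critical level. He also observed that a symmetric treatment of the two variables calls for a theory on two-dimensional discs. Alfonsi and Young \cite{AY} later proposed to use the higher current algebras of Faonte, Hennion and Kapranov \cite{FHK} for this purpose.

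The higher current algebra of a reductive Lie algebra $\fa$ is the dg Lie algebra $L\fa=\fa\ox R\Gamma(\mathbb A^2\setminus\{0\},\cO)$. Its cohomology consists of
\[
L_+\fa=\fa\ox\CC[z_1,z_2]\quad\text{and}\quad L_-\fa=\fa\ox z_1^{-1}z_2^{-1}\CC[z_1^{-1},z_2^{-1}],
\]
in degrees $0$ and $1$. Each invariant \emph{cubic} form $\theta$ on $\fa$ defines a central extension, and we call $\theta$ the level. We normalize it so that a $\beta\gamma$-system with values in a representation $R$ has level $-\tr_Rx^3$.

The cohomology of the vacuum module $\VV$ is the exterior algebra $\Lambda L_-\fa$. We define the \emph{centre} to be the subalgebra
\[
\fz(\fa,\theta):=\operatorname{Im}\bigl(\Ext^\bullet(\VV,\VV)\to\Lambda L_-\fa\bigr),
\]
where the map is evaluation on the vacuum. Its elements are the vectors that are $L_+\fa$-invariant up to coherent homotopy. In one variable the same definition gives the Feigin--Frenkel centre.

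Collect the generators of $L_-\g$ into an odd $\g$-valued power series $b(z)$. For a matrix Lie algebra, the candidates for Segal--Sugawara vectors are the Taylor coefficients of $\tr b(z)^j$ with $j\geq3$ odd. At $z=0$ these give the primitive generators of $(\Lambda\g)^\g$, apart from one generator in type $D$. The lowest of them is the Cartan $3$-form $P_3=(b(0),[b(0),b(0)])$, which makes sense for every simple $\g$. The question is at which levels, if any, these vectors are central. Since $\tr(\ad x)^3=0$, the natural guess is again level zero.

\subsection{}
That guess is wrong. The answer is simplest after adding a one-dimensional summand. Let $\g$ be $\fsl_n$ ($n\geq2$), $\fso_n$ ($n\geq5$) or $\fsp_n$ ($n\geq4$ even). Put $q(x)=\tr x^2$ in the first case and $q(x)=\frac12\tr x^2$ in the other two. On $\gt:=\g\oplus\CC$ consider the levels
\[
\theta_{k,\mu}(x,y)=k\tr x^3+3y\,q(x)+\mu y^3,
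\]
with $k=0$ for $\fso_n$ and $\fsp_n$. We call $\theta_{k,\mu}$ \emph{critical} if $\mu=\mu_c$, where
\begin{equation}\label{crit}
\mu_c:=\frac{n}{k^2-n^2}\quad(\fsl_n,\ k\neq\pm n),\qquad
\mu_c:=\frac{-1}{2(n-4)}\quad(\fso_n),\qquad
\mu_c:=\frac{-1}{2(n+4)}\quad(\fsp_n).
\end{equation}
The vacuum module is graded by \emph{depth}, with $z_i^{-1}$ of depth one.

\begin{thm}\label{main}
Let $\theta$ be a critical level for $\gt$.
\begin{enumerate}[(i)]
\item Every Taylor coefficient of $\tr b(z)^j$, $j\geq3$, belongs to $\fz(\gt,\theta)$.
\item Fix $D$. For all sufficiently large $n$, and in depths at most $D$, the centre $\fz(\gt,\theta)$ equals $(\Lambda L_-\g)^{L_+\g}$. In these depths it is the exterior algebra freely generated by the coefficients in (i), with $j$ odd for $\fsl_n$ and $j\equiv3\bmod4$ otherwise.
\end{enumerate}
\end{thm}

In the range of (ii) we also compute the whole relative derived centre (Theorem \ref{degen}). In one variable the derived centre was found by Frenkel and Teleman \cite{FT}. Our second result shows that \eqref{crit} is forced.

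\begin{thm}\label{unique}
\hspace{0pt}
\begin{enumerate}[(i)]
\item Let $\g$ be as above and of rank at least two, with $k\neq\pm n$. Then $P_3\in\fz(\gt,\theta_{k,\mu})$ if and only if $\mu=\mu_c$.
\item Let $\g$ be any simple Lie algebra not of type $A_1$ or $G_2$. Then $P_3\in\fz(\g,\theta)$ if and only if $\g\cong\fsl_n$ and $\theta=\pm n\tr x^3$.
\end{enumerate}
\end{thm}

\subsection{}
Here is the idea of the proof. A parabolic Wakimoto realization gives a Harish-Chandra homomorphism from $\gt$ to a Levi subalgebra, and shifts the level by the cubic trace on the nilradical. A maximal Levi subalgebra of $\gt$ has two simple summands and a two-dimensional centre. At the level \eqref{crit} the shifted level splits as a sum of two critical levels, so the Harish-Chandra homomorphism behaves like a coproduct. This forces the first obstruction to lifting an invariant to be primitive. In large rank the primitive classes are given by cyclic homology, and none of them can occur as an obstruction. Small ranks then follow by restriction.

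\subsection{}
We add some comments on earlier work and on what is left open.

Free fields for higher Kac--Moody algebras appear in \cite{GW,GWW}, and Yano \cite{Ya} has constructed Wakimoto-type realizations of the corresponding factorization algebras. We do not claim the realization itself as new. We include an algebraic version because we need parabolic subalgebras and the induced map on cohomology. It removes the anomaly by Shapiro's lemma, following \cite{FF90}. The computation of Lie algebra cohomology in large rank goes back to \cite{LQ,Ts,LP}, and was applied to holomorphic gauge theories in \cite{BGKWWY}. As far as we know, neither the critical level nor the Segal--Sugawara vectors were known in dimension two.

The shifted level $\theta+\sum_{\alpha>0}\alpha^3$ on a Cartan subalgebra has the shape of the prepotential of a five-dimensional gauge theory \cite{IMS}. Cubic forms of this kind, with one extra variable, also arise in solutions of the associativity (WDVV) equations \cite{MH,BG}. For $k=0$ in types $A$ and $D$ one has $\mu_c=-1/|\Gamma|$, where $\Gamma\subset SL_2$ is the McKay group. This suggests the critical level in type $E$, but we do not prove an existence theorem there.

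We also do not treat the extra generator in type $D$, or the higher generators at the two levels of Theorem \ref{unique}(ii). For fixed $n$ and large depth we do not know whether the traces generate the whole centre. Finally, $L\g$ is the derived current algebra and not the iterated loop algebra of \cite{Y}, so there is no conflict with the theorem proved there.

\subsection{}
Section \ref{sec:vac} introduces vacuum modules and a spectral sequence that computes the centre. Section \ref{sec:HC} constructs the Harish-Chandra homomorphism. Theorems \ref{main} and \ref{unique} are proved in Sections \ref{sec:main} and \ref{sec:unique}. The appendix computes the anomaly of a linear $\beta\gamma$-system.

\section{Vacuum modules in dimension two}\label{sec:vac}

We work over $\CC$ and use the Koszul sign rule. The symbol $\pm$ stands for a sign whose value plays no role.

\subsection{The punctured plane}
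Let $\cO=\CC[z_1,z_2]$ and $\fm=(z_1,z_2)$. Following \cite{FHK}, we model $R\Gamma(\mathbb A^2\setminus\{0\},\cO)$ by the commutative dg algebra
\[
A=\CC[z_1,z_2,z_1^*,z_2^*,dz_1^*,dz_2^*]\big/(z_1z_1^*+z_2z_2^*-1,\ z_1dz_1^*+z_2dz_2^*),
\]
with $\dbar z_i=0$ and $\dbar z_i^*=dz_i^*$. It lives in degrees $0$ and $1$ and carries an action of $GL_2$. We give $z_i$ depth $-1$ and $z_i^*$ depth $1$.

The cohomology is $H=H_+\oplus H_-$, with $H_+=\cO$. The space $H_-$ lies in degree one and is the graded dual of $\cO\,dz_1dz_2$ under the residue pairing. Its part of lowest depth, namely depth two, is spanned by $\omega=z_2^*dz_1^*-z_1^*dz_2^*$. Fix $GL_2$-equivariant chain maps $i:H\to A$ and $p:A\to H$, with $i|_\cO$ the inclusion, and an equivariant homotopy $h$, such that
\[
pi=1,\qquad 1-ip=\dbar h+h\dbar,\qquad h^2=hi=ph=0.
\]

Let $\fa$ be the Lie algebra of a connected reductive group $G$. Put $L=L\fa=\fa\ox A$ and $L_\pm=L_\pm\fa=\fa\ox H_\pm$. An invariant cubic form $\theta$ defines a Chevalley--Eilenberg cocycle of degree two \cite{FHK},
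\[
\varphi_\theta(x_0a_0,x_1a_1,x_2a_2)=\pm\theta(x_0,x_1,x_2)\Res(a_0\,\del a_1\,\del a_2).
\]
It is $G\times GL_2$-invariant. It vanishes on $L_+$, and whenever one argument lies in $\fa\ox1$. The normalization of $\Res$ is fixed in Lemma \ref{RR}.

\subsection{Modules}
All spaces are graded by degree and depth. We write $C^\bullet(L,M)$ for the finite sums of homogeneous maps $\Sym(L[1])\to M$, and $Q$ for the differential with trivial coefficients. A \emph{module of level $\theta$} is a space $M$ together with an element $\delta=\sum_{r\geq0}m_r\in C^1(L,\End M)$ of depth zero, where $m_r$ takes $r$ arguments, such that
\begin{equation}\label{MC}
Q\delta+\delta^2=\varphi_\theta .
\end{equation}
This is the same as an $L_\infty$-module over the central extension, with the central element acting by a fixed scalar. For two modules of the same level, $C^\bullet(L,\Hom(M,M'))$ is a complex. Its cohomology is $\Ext^\bullet(M,M')$, and its cocycles of degree zero are the morphisms. Since $\varphi_\theta$ vanishes on $L_+$, we also have the complex $C^\bullet(L_+,M)$.

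Call $M$ \emph{minimal} if $m_0=0$. Then $m_1$ is an action of the graded Lie algebra $H(L)=L_+\ltimes L_-$.

A \emph{vacuum module} is a minimal module $\VV$ with the following two properties. First, $\VV=\Lambda L_-$ is the $H(L)$-module induced from the trivial $L_+$-module $\CC\vac$. Second, $\delta$ is $G\times GL_2$-invariant, and for $r\geq2$ the operation $m_r$ vanishes whenever one argument lies in $\fa\ox1$. For degree reasons, every operation with all arguments in $L_+$ kills $\vac$.

\begin{prop}\label{vacprop}
Vacuum modules exist at every level. If $\VV$ is one and $M$ is a module of the same level, then restriction to $L_+$ followed by evaluation on $\vac$ is a surjective quasi-isomorphism
\[
C^\bullet(L,\Hom(\VV,M))\longrightarrow C^\bullet(L_+,M).
\]
\end{prop}

\begin{proof}
We start with the second statement. Filter $\Sym(L[1])\ox\Lambda L_-$ by the total number of factors. Each $m_r$, evaluated on $r$ elements of $L$, has degree at most one. It therefore lowers the number of factors unless $r=1$ and the argument has degree one. So the associated graded is the symmetric algebra of the complex $L[1]\to L_-$, which is quasi-isomorphic to $L_+[1]$. The induced filtrations on cochains are complete, and the statement follows.

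For existence, let $V_0=U(L)\ox_{U(L_+)}\CC$. This is a cocommutative dg coalgebra, so the commutative algebra $V_0^*$ acts on it by contraction. The same count of factors shows that the restriction of relative cochains
\[
C^\bullet(L,\fa;V_0^*)\to C^\bullet(L_+,\fa)
\]
is a quasi-isomorphism. In depth zero the target is $\CC$, placed in degree zero. Hence $\varphi_\theta$ is the coboundary of a relative cochain $\psi$ of degree one, which we may take $GL_2$-invariant. Moreover $\psi(x_1,\dots,x_r)$ vanishes on $\vac$ when all $x_i\in L_+$. Adding $\psi$ to the action of $L$ turns $V_0$ into a module of level $\theta$. As $V_0^*$ lies in degrees $\leq0$, this changes neither the differential nor the action of the elements of degree one.

Symmetrization identifies $V_0$ with $\Sym(L/L_+)$ as a complex, and $(i,p,h)$ induces an equivariant contraction of it onto $\Lambda L_-$ that preserves symmetric degree. Transfer the module structure along this contraction. The perturbation lemma applies as usual, because the right side of \eqref{MC} is a scalar. Arguments in $\fa\ox1$ enter only through $m_1$, which commutes with the contraction. The side conditions then show that such arguments drop out of the higher transferred operations. The result is a vacuum module.
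\end{proof}

In particular any two vacuum modules of the same level are isomorphic.

\subsection{The centre}
Define
\[
\cK=\cK(\fa,\theta):=C^\bullet(\fa\ox\fm,\VV)^G .
\]
This is the relative subcomplex of $C^\bullet(L_+,\VV)$. It is also a retract: restrict to $\fa\ox\fm$ and project onto the invariants. It is finite-dimensional in each depth.

We call the number of arguments of a cochain its \emph{ghost number}. Filtering by ghost number gives a $GL_2$-equivariant spectral sequence with
\[
E_2^{s,j}=H^s(\fa\ox\fm,\Lambda^jL_-)^G,\qquad d_r:E_r^{s,j}\to E_r^{s+r,\,j-r+1}.
\]
By Proposition \ref{vacprop}, the centre is
\[
\fz(\fa,\theta)=E_\infty^{0,\bullet}\subset E_2^{0,\bullet}=(\Lambda L_-)^{L_+}.
\]
It is a subalgebra. Indeed, the component without arguments of a cocycle in $C^\bullet(L,\End\VV)$ is $H(L)$-linear, so it is multiplication by its value on $\vac$; and cocycles can be composed.

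Using an invariant form on $\fa$, we view the elements of $\cK$ as invariant polynomials in the Taylor coefficients $\del^Ib$ and $\del^Ic$ of two odd $\fa$-valued series $b(z)$ and $c(z)$, where $c(0)=0$. The $\del^Ib$ span $L_-$ and the $\del^Ic$ are the ghosts. The page $E_2$ is the cohomology of the derivation $Q_0$ given by $Q_0c=-\frac12[c,c]$ and $Q_0b=-[c,b]$. We write $\{f,g\}=\del_1f\,\del_2g-\del_2f\,\del_1g$.

\subsection{The abelian summand}
Now take $\fa=\gt$ and $\theta=\theta_{k,\mu}$. We keep the names $b,c$ for the components in $\g$, and write $\eta,t$ for the corresponding components in $\CC$. Put
\[
S=q(\del_1c,\del_2c),\qquad \Sigma=S+\mu\,\del_1t\,\del_2t .
\]
The \emph{order} of a monomial is its degree in $b$ plus its degree in $t$.

\begin{lem}\label{ab}
For a suitable choice of $\VV$, and after rescaling $\eta$ by a universal constant, the following hold.
\begin{enumerate}[(i)]
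\item The cochains not involving $\eta$ form a subcomplex $\cK^\circ\subset\cK$. Its differential is independent of $\mu$ and polynomial in $k$. Setting $t=0$ in $\cK^\circ$ gives $\cK(\g,k\tr x^3)$.
\item The differential of $\cK^\circ$ does not increase the order. The part that preserves the order is $Q_0+\delta_t$, where $\delta_t$ is the derivation sending $b$ to a nonzero multiple of $\{t,c\}$ and killing $c$ and $t$.
\item $E_2(\cK)=E_2(\cK^\circ)\ox\Lambda[\del^I\eta]$, and $d_2(\del^I\eta\cdot f)=\del^I\Sigma\cdot f-\del^I\eta\cdot d_2f$.
\item If $\mu\neq0$, then $\fz(\gt,\theta)\subset\Lambda L_-\g$.
\end{enumerate}
\end{lem}

\begin{proof}
In the proof of Proposition \ref{vacprop} take $\psi=k\psi_0+\psi_1+\mu\psi_3$, where $\psi_w$ has weight $w$ for rescalings of the summand $\CC$, and $\psi_3$ is pulled back from that summand. For arguments in $L_+$, the cochain $\psi_3$ acts as zero on $V_0(\g)\ox\vac$. This gives (i).

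On $V_0(\g)\ox\vac$, and for arguments in $L_+$, both $\psi_0$ and $\psi_1$ lower the PBW degree, since they vanish on $\vac$. The first contains no $t$ and the second exactly one. So the order does not increase. On the associated graded space $\Sym(L\g/L_+\g)$, the cochain $\psi_1$ acts by the derivation given by its linear term. By degree and $G$-invariance, that term pairs $t$ and one argument $x\in L_+\g$ with an element $x'\in L\g$ of degree one. The equation defining $\psi$ shows that its value is $\pm\varphi_\theta(t,x,x')$. The projection onto $\Lambda L_-\g$ intertwines this derivation with $\delta_t$, and the action of $L_+\g$ with $Q_0$. Hence the homotopy contributes nothing to the order-preserving part of the transferred differential. This proves (ii).

The first claim of (iii) is clear. For the second, let $e\in L\CC$ be a cocycle representing $\del^I\eta$. It is central in $L$, so contraction with $e$ commutes with $Q$. Contract \eqref{MC} with $e$. We obtain an operator on $\cK$, equal to multiplication by $\del^I\eta$ plus terms that raise the ghost number, whose commutator with the differential is multiplication by $\varphi_\theta(e,\cdot,\cdot)$. This cochain is $\del^I\Sigma$, up to a universal constant.

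By (ii), $d_2$ creates at most one $t$ on $E_2(\cK^\circ)$. So for $f\in E_2^{0,\bullet}$ the part of $d_2f$ quadratic in $t$ is $\mu\sum_I\del^I(\del_1t\,\del_2t)\,\del f/\del(\del^I\eta)$. The elements $\del^I(\del_1t\,\del_2t)$ are linearly independent, and (iv) follows.
\end{proof}

\section{The Harish-Chandra homomorphism}\label{sec:HC}

Let $\fa=\fn^-\oplus\fl\oplus\fn$, where $\fp=\fl\oplus\fn$ and $\fp^-=\fl\oplus\fn^-$ are opposite parabolic subalgebras. This section proves the following.

\begin{prop}\label{HC}
Let $\theta'=\theta|_\fl+\tr_\fn(\ad x)^3$. There is a depth-preserving morphism of spectral sequences
\[
E_r(\cK(\fa,\theta))\to E_r(\cK(\fl,\theta')),\qquad r\geq2 .
\]
On $E_2$ it is the restriction map, induced by the inclusion $\fl\subset\fa$ on arguments and by the projection $\fa\to\fl$ on values.
\end{prop}

Fix a central element of $\fl$ whose eigenvalues on $\fn$ are positive integers. Its eigenvalues will be called \emph{weights}.

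\subsection{Vector fields on the space of modes}
The Lie algebra $\fa$ acts on the big cell $\exp\fn\cong\fn$ by polynomial vector fields $v_x$. At $g=e^X$ they are given by $\dot gg^{-1}=(\Ad_gx)_\fn$.

Let $\cR$ be the algebra of finite sums of homogeneous functionals on $\Sym(L[1]\oplus\fn\ox H)$, where homogeneity now includes weight. Let $c$ and $\gamma$ be the tautological elements of $L$ and $\fn\ox H$ with coefficients in $\cR$. They have total degrees $1$ and $0$. With $\nabla=Q+\dbar$ we have $\nabla c=-\frac12[c,c]$. Define $X$, with values in $\fn\ox A$, and extend $Q$ to a derivation of $\cR$, by
\begin{equation}\label{tree}
X=i\gamma+h\,v_c(X),\qquad Q\gamma=p\,v_c(X).
\end{equation}
The first equation is solved by iteration in powers of $c$. Put $\Phi=(\Ad_{e^X}c)_\fl$.

\begin{lem}\label{shapiro}
We have $Q^2=0$ and $\nabla\Phi=-\frac12[\Phi,\Phi]$, so that $\Phi$ defines a map of dg algebras $\Phi^*:C^\bullet(L\fl)\to\cR$. Setting $\gamma=0$ and restricting $c$ to $L\fp^-$ gives a quasi-isomorphism $\iota^*:\cR\to C^\bullet(L\fp^-)$.
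\end{lem}

\begin{proof}
Let $F=\nabla X-v_c(X)$. Equation \eqref{tree} and the side conditions give $hX=0$, $pF=0$ and $hF=0$. Hence $F=h\nabla F$. Since $x\mapsto v_x$ is a Lie algebra homomorphism, $\nabla v_c(X)$ is, up to sign, the derivative of $v_c$ at $X$ in the direction $F$. Also $hQ^2X=0$. So $F$ is obtained from itself by an operator that raises the degree in $c$, and therefore $F=0$. It follows that $Q^2X=0$, and $Q^2\gamma=pQ^2X=0$.

The equation $F=0$ says that the gauge transform $\Ad_gc-(\nabla g)g^{-1}$, with $g=e^X$, takes values in $\fp^-$. It satisfies the Maurer--Cartan equation, and so does its $\fl$-component $\Phi$.

For the last claim, filter by the number of factors. The linear part of the differential on $L[1]\oplus\fn\ox H$ is $\dbar$ plus the projection $L\to\fn\ox H$. The quotient of this complex by $L\fp^-[1]$ is the cone of $p:\fn\ox A\to\fn\ox H$, which is acyclic.
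\end{proof}

\subsection{Normal ordering}
Choose homogeneous coordinates $\gamma^\nu$ on $\fn\ox H$, with $\nu\in I_\pm$ labelling those on $\fn\ox H_\pm$, and let $\beta_\nu=\del/\del\gamma^\nu$. The Fock module is
\[
\mathsf M=\CC[\gamma^\nu]_{\nu\in I_+}\ox\Lambda[\beta_\nu]_{\nu\in I_-},
\]
with vacuum killed by $\beta_\nu$ for $\nu\in I_+$ and by $\gamma^\nu$ for $\nu\in I_-$. We abbreviate the four kinds of operators to $\gamma_\pm$ and $\beta_\pm$. The degrees of $\gamma_+,\beta_+,\gamma_-,\beta_-$ are $0,0,-1,1$.

Every element of $\cR$ acts on $C^\bullet(L,\mathsf M)$. To see this, fix homogeneous arguments in $L$. What remains is a series in $\gamma$ of fixed depth and weight. It has bounded polynomial degree, because each $\gamma^\nu$ has negative weight. Only finitely many annihilation operators act nontrivially on a given vector, and the depth then leaves finitely many choices of creation operators. The action is faithful. The same reasoning shows that
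\[
D_0=Q_c+\sum_\nu :\!(Q\gamma^\nu)\,\beta_\nu\!:
\]
is well defined, where $Q_c$ is the differential on the arguments in $L$. It satisfies $[D_0,f]=Qf$ for $f\in\cR$.

Compute $D_0^2$ by Wick's formula. The terms with at most one contraction cancel, since $Q^2=0$. The double contractions leave
\begin{equation}\label{anom}
D_0^2=\alpha:=\sum_{\sigma\in I_+,\ \nu\in I_-}\pm\,
\frac{\del(Q\gamma^\nu)}{\del\gamma^\sigma}\,\frac{\del(Q\gamma^\sigma)}{\del\gamma^\nu}\ \in\cR .
\end{equation}
Each coefficient of $\alpha$ is a finite sum. Indeed, it fixes the difference of the depths of $\gamma^\sigma$ and $\gamma^\nu$ up to finitely many choices, and these depths have opposite signs. We have $Q\alpha=[D_0,D_0^2]=0$.

The same construction applies to the linear vector fields $v_x(X)=-xX$ on a representation $R$ of $\fl$, and gives a cocycle $\alpha_R\in C^2(L\fl)$. By Lemma \ref{RR} it is cohomologous to $-\varphi_{\tr_Rx^3}$.

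\subsection{The Wakimoto module}
Let $(\VV',\delta')$ be a vacuum module for $\fl$ of level $\theta'$. Its depths are bounded below, so $\Phi^*\delta'$ acts on cochains with values in $W:=\mathsf M\ox\VV'$.

A cochain of weight zero on $L\fp^-$ depends only on the $\fl$-components of its arguments. Hence $\iota^*\alpha=\alpha_\fn$, and the cocycle $\varphi_\theta-\alpha-\Phi^*\varphi_{\theta'}$ restricts to $\varphi_{\theta|_\fl}-\alpha_\fn-\varphi_{\theta'}$. This is exact, by the choice of $\theta'$. By Lemma \ref{shapiro} there is $\chi\in\cR$, of degree one, depth zero and weight zero, with
\[
Q\chi=\varphi_\theta-\alpha-\Phi^*\varphi_{\theta'}.
\]
The operator $D_0+\Phi^*\delta'+\chi$ then has square $\varphi_\theta$, so it makes $W$ a module of level $\theta$. This module is minimal, because $Q\gamma$ and $\Phi$ vanish at $c=0$ and no function of $\gamma$ alone has degree one.

We may arrange that $\chi$ vanishes when $c$ lies in $L_+$ and $\gamma_-=0$. On that locus $X=i\gamma$, the vector field $Q\gamma$ is tangent to $\fn\ox H_+$, and $Q\chi=0$. For reasons of degree and depth, $\chi$ restricts there to a $1$-cocycle $\chi_0$ of $\fa$ with values in $\CC[\fn]$. By weights, $\chi_0$ vanishes on $\fn$ and is a character on $\fl$. Extend this character to a cocycle on $L\fl$ by taking the constant term of $p$, and subtract its pullback under $\Phi$ from $\chi$. Now $\chi_0|_\fp=0$. Induction on the weight, using the cocycle equation, shows that for $x\in\fn^-$ the function $\chi_0(x)$ is killed by all $v_{x'}$ with $x'\in\fn$. It is then a constant of nonzero weight, so it is zero.

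The module $W$ has the following properties.
\begin{enumerate}[(a)]
\item The vector $\vac\ox\vac$ is killed by all operations with arguments in $L_+$. The subspace $\vac\ox\VV'$ is an $L_+\fp$-submodule, on which $L_+\fp$ acts through $L_+\fl$.
\item Each $x\in L_-$ acts on the graded-commutative algebra $W$ as multiplication by an element congruent to $x_\fl$ modulo $\beta$ and $\gamma$.
\item The operation $m_1$ of $L_+\fp$ is the tensor product of its action on $\VV'$ and the action on $\mathsf M$ by the derivations induced by $v$.
\end{enumerate}
Property (a) follows from the previous paragraph, together with the equality $(\Ad_gx)_\fl=x_\fl$ for $x\in\fp$. For (b), the only terms of degree one are functions of $\gamma_+$ times either a $\beta_-$ or an element of $L_-\fl$. For (c), the function $\chi(x)$ has degree zero, so it does not involve $\gamma_-$ and vanishes.

\subsection{Proof of Proposition \ref{HC}}
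By (a) and Proposition \ref{vacprop} there is a morphism $\VV\to W$ of depth and weight zero that preserves the vacuum. Its component without arguments is $H(L)$-linear. By (b) it is the algebra map that, modulo $\beta$ and $\gamma$, is induced by the projection $\fa\to\fl$. We obtain maps of filtered complexes
\[
\cK(\fa,\theta)\longrightarrow C^\bullet(L_+\fp,W)_0\xleftarrow{\ \jmath\ }C^\bullet(L_+\fl,\VV')\longrightarrow\cK(\fl,\theta').
\]
Here the subscript denotes weight zero, $\jmath$ comes from (a), and the last map is the retraction. All four complexes are finite-dimensional in each depth.

It remains to see that $\jmath$ is invertible on $E_2$. For the differential given by $m_1$, it has a left inverse: restrict to $L_+\fl$ and set $\beta=\gamma=0$. Filter by the total degree in $\gamma_+$ and the ghosts of $L_+\fn$. By (c), the associated graded differential is the sum of the differential of $L_+\fl$ and the Koszul differential that sends $\gamma_+$ to those ghosts. So only degree zero contributes to cohomology. In that degree, weight zero excludes the $\beta_-$. Thus the left inverse is a quasi-isomorphism, and the composite on $E_2$ is the restriction map. \qed

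\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection{Factorization of the critical level}
We use the following Levi subalgebras $\fl=\g_1\oplus\g_2\oplus\CC^2$ of $\gt$, with coordinates $(y,s)$ on the centre.

For $\g=\fsl_n$, take $\g_i=\fsl_{n_i}$ with $n=n_1+n_2$, and $x=\operatorname{diag}(x_1+n_2s,\,x_2-n_1s)$. We call this Levi subalgebra \emph{admissible} if $k+n_2-n_1\neq0$.

For $\g=\fso_n$ or $\fsp_n$, take $\g_1=\fsl_{n_1}$ and let $\g_2$ be of the same type as $\g$, of size $n_2=n-2n_1$. Here $x$ acts as $x_1+s$ on an isotropic subspace of dimension $n_1$. All such Levi subalgebras are called admissible.

In both cases $\g_1$ and $\g_2$ are required to be among the algebras listed in the introduction.

\begin{lem}\label{factor}
Let $\theta$ be critical and $\fl$ admissible. Then $\fl=\gt_1\oplus\gt_2$ in such a way that $\theta'$ is the sum of critical levels for $\gt_1$ and $\gt_2$. The coordinate $y$ is a linear combination of the central coordinates $y_1,y_2$ with both coefficients nonzero.
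\end{lem}

\begin{proof}
For $\fsl_n$ we have $\fn=\Hom(\CC^{n_2},\CC^{n_1})$. For $\fso_n$ and $\fsp_n$, put $\varepsilon=1$ and $\varepsilon=-1$ respectively. Then $\fn$ is the sum of $\CC^{n_1}\ox\CC^{n_2}$ and the exterior, respectively symmetric, square of $\CC^{n_1}$. The cubic trace of $Y\in\mathfrak{gl}_{n_1}$ on that square is $(n_1-4\varepsilon)\tr Y^3+3\tr Y\tr Y^2$. In all cases, expanding gives
\begin{equation}\label{shifted}
\theta'=\sum_{i=1}^2\bigl(k_i\tr x_i^3+3(y+\lambda_is)\,q(x_i)\bigr)+\mu y^3+3Cys^2+C(\lambda_1+\lambda_2)s^3,
\end{equation}
with the following constants:
\[
\begin{array}{c|ccccc}
 & k_1&k_2&\lambda_1&\lambda_2&C\\ \hline
\fsl_n& k+n_2&k-n_1&n_2(n+k)&n_1(n-k)&nn_1n_2\\
\fso_n,\ \fsp_n& n_1+n_2-4\varepsilon&0&n-4\varepsilon&2n_1&n_1
\end{array}
\]
Condition \eqref{crit} says that $\lambda_1\lambda_2\neq0$ and $\mu=-C/\lambda_1\lambda_2$. Admissibility gives $\lambda_1\neq\lambda_2$. Put $y_i=y+\lambda_is$. The last three terms of \eqref{shifted} then add up to $\mu_1y_1^3+\mu_2y_2^3$, where
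\[
\mu_1=\frac{C}{\lambda_1(\lambda_1-\lambda_2)},\qquad \mu_2=\frac{C}{\lambda_2(\lambda_2-\lambda_1)} .
\]
Substituting from the table, $\mu_i$ is the value \eqref{crit} for $(\g_i,k_i)$. Finally $(\lambda_1-\lambda_2)y=\lambda_1y_2-\lambda_2y_1$.
\end{proof}

The tensor product of vacuum modules for $\gt_1$ and $\gt_2$ is a vacuum module for $\fl$. So the target of Proposition \ref{HC} is the spectral sequence of $\cK_1\ox\cK_2$, where $\cK_i$ is the complex of $\gt_i$ at its critical level. It is graded by the depths in the two factors separately.

\subsection{The second page in large rank}
\begin{lem}\label{stable}
Let $n>2D$. In depths at most $D$, the algebra $E_2(\cK^\circ)$ is free graded-commutative on the $\del^It$ with $I\neq0$, the $\del^IS$, and a space $\cP$ of classes represented by single traces. Moreover:
\begin{enumerate}[(i)]
\item $\cP$ is spanned by elements of odd degree in $b$ and of ghost number $0$, $1$ or $2$;
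\item its part of ghost number zero has as a basis the $\del^I\tr b^j$, with $j$ as in Theorem \ref{main}(ii);
\item $\cP$ is independent of $n$, and the space for $\fso_n$ or $\fsp_n$ is a direct summand of the space for $\fsl_n$.
\end{enumerate}
\end{lem}

\begin{proof}
The variable $t$ contributes a free tensor factor. The rest is the complex $C^\bullet(\g\ox\mathcal I)^G$, where $\mathcal I$ is the augmentation ideal of $B=\cO[\epsilon]/\epsilon^2$ and the ghost is $c+\epsilon b$.

Each variable has positive depth, so a monomial has at most $D$ factors. By the fundamental theorems of invariant theory, the complex is freely generated by the traces of cyclic words of length at least two. For $\fso_n$ and $\fsp_n$ the words are taken modulo signed reversal. The differential preserves single traces. The complex of single traces is the reduced cyclic cochain complex of $B$ with the words of length one removed, or its summand fixed by reversal \cite{LQ,Ts,LP}.

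We compute the cyclic homology by its degree $j$ in $\epsilon$, using the standard facts in \cite[Chapters 3--4]{Lo}. For $j=0$ it is $\fm$ in length one and $\Omega^1_\cO/d\cO\cong\Omega^2_\cO$ in length two. The latter is dual to the span of the $\del^IS$.

For $j>0$, the Hochschild homology of $\CC[\epsilon]/\epsilon^2$ vanishes if $j$ is even. If $j$ is odd it is one-dimensional in each of the degrees $j-1$ and $j$. The K\"unneth formula then gives $HH_r(B)=\Omega_\cO^{r-j+1}\oplus\Omega_\cO^{r-j}$ in degree $j$. For $j>0$, Connes' sequence breaks into short exact sequences $0\to HC_{r-1}\to HH_r\to HC_r\to0$. So the homology in length $j+s$, that is, in ghost number $s$, is $\Omega^s_\cO$. It vanishes for $s>2$. For $s=0$ it is dual to the span of the $\del^I\tr b^j$. Reversal multiplies $\tr b^j$ by $(-1)^{j(j+1)/2}$, which gives the congruence condition in (ii).
\end{proof}

From now on $\theta$ is critical. In the range of Lemma \ref{stable} we may use the $\del^I\Sigma$ as generators in place of the $\del^IS$. The quotient
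\[
\cQ:=E_2(\cK)\big/(\del^I\eta,\ \del^I\Sigma)
\]
is then free graded-commutative on $\cP$ and the $\del^It$. By Lemma \ref{ab}(iii), $d_2$ descends to $\cQ$. The projection $E_2(\cK)\to\cQ$ is a quasi-isomorphism for $d_2$, because the pairs $(\del^I\eta,\del^I\Sigma)$ form a Koszul complex. We may therefore regard $\cQ$ as the second page of the spectral sequence.

Restriction to an admissible Levi subalgebra sends $\eta$ to $\eta_1+\eta_2$. It sends $\Sigma$ to $\Sigma_1+\Sigma_2$, since $\mu y^2+Cs^2=\mu_1y_1^2+\mu_2y_2^2$. If $n_1$ and $n_2$ are large, it induces an algebra map
\[
\Delta:\cQ\to\cQ_1\ox\cQ_2,
\]
which is the second page of a morphism of spectral sequences.

Modulo decomposable elements, $\Delta$ sends a generator $f$ to $\Delta_1f\ox1+1\ox\Delta_2f$, and \emph{both $\Delta_1$ and $\Delta_2$ are injective} on the space of generators. For $\del^It$ this is the last statement of Lemma \ref{factor}. For a single trace, substitute block-diagonal matrices. The terms containing the centre of $\fl$ are decomposable or involve $\eta_i$. What remains is a nonzero multiple of the same trace in each factor, and Lemma \ref{stable}(iii) applies.

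\subsection{Degeneration}
\begin{thm}\label{degen}
For each $D$ there is $n(D)$ with the following property. For all $n\geq n(D)$ and all critical levels, the spectral sequence degenerates at $\cQ$ in depths at most $D$. In particular, in these depths,
\[
\operatorname{gr}H^\bullet(\cK)\cong\Sym\cP\ox\Lambda[\del^It]_{I\neq0},
\]
where $\Sym$ is the graded-symmetric algebra, and $\fz(\gt,\theta)=(\Lambda L_-\g)^{L_+\g}$.
\end{thm}

\begin{proof}
We first note that, in any given depth, degeneration implies the statement about the centre. It shows that $\fz$ maps onto the part of $\cQ$ of ghost number zero. That part is $(\Lambda L_-\g)^{L_+\g}$, and $\fz$ is contained in this space by Lemma \ref{ab}(iv).

We prove degeneration by induction on $D$, for the three series together. The case $D=0$ is trivial. Take $n\geq n(D-1)$ so large that, for every $k$, there is an admissible Levi subalgebra with $n_1,n_2>\max(2D,n(D-1))$. This is possible because admissibility excludes at most one value of $n_1$.

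Suppose that some differential is nonzero in depth $D$, and let $d_r$ be the first. Choose $f\in\cQ$, of depth $D$ and homogeneous in ghost number and in $b$, with $d_rf\neq0$. By induction, all differentials vanish on the summands of $\cQ_1\ox\cQ_2$ in which both depths are positive, since both are then less than $D$. So $\Delta(d_rf)$ has no component in these summands.

It follows that $d_rf$ has a nonzero term linear in the generators. Otherwise, let $u$ be its component of lowest polynomial degree $m\geq2$, and let $f_a$ run over a basis of generators. The component of $\Delta(d_rf)$ of polynomial bidegree $(1,m-1)$ is
\[
\sum_a\Delta_1f_a\ox\Delta_2\bigl(\del u/\del f_a\bigr).
\]
This is nonzero, because $\Delta_1$ and $\Delta_2$ are injective. Both of its tensor factors have positive depth, which is a contradiction.

The generators have ghost number at most two, and $d_r$ raises the ghost number by $r\geq2$. Hence $r=2$, the element $f$ has ghost number zero, and the linear term lies in $\cP$. That term has odd degree in $b$, so $f$ has positive even degree in $b$. By Lemma \ref{stable}(ii), $f$ is a sum of products of at least two elements $\del^I\tr b^j$. Each of these has depth less than $D$, and so lies in $\fz$ by induction. Since $\fz$ is an algebra, $f\in\fz$. Therefore $d_2f=0$, a contradiction.
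\end{proof}

\subsection{Descent to small rank}
Part (ii) of Theorem \ref{main} follows from Theorem \ref{degen} and Lemma \ref{stable}.

For part (i), fix $\g$, a critical level, and a coefficient $\del^I\tr b^j$. We realize $\gt$ as a summand of an admissible Levi subalgebra of a much larger algebra at a critical level. For $\fsl_n$ with parameter $k$, take $\g=\g_1$ in $\fsl_{n+m}$ with parameter $k-m$. This is allowed for all large $m$, because $k\neq\pm n$. For $\fso_n$ or $\fsp_n$, take $\g=\g_2$ in the algebra of the same type and of size $n+2m$.

For large $m$, the element $\del^I\tr b^j$ is central for the larger algebra. By Proposition \ref{HC} its restriction survives in the spectral sequence of $\cK_1\ox\cK_2$. Take the component of depth zero in the other factor. This gives an element of $\fz(\gt,\theta)$ congruent to $\del^I\tr b^j$ modulo the $\del^J\eta$. By Lemma \ref{ab}(iv) it equals $\del^I\tr b^j$. \qed

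\section{Proof of Theorem \ref{unique}}\label{sec:unique}

The vector $P_3$ has depth six and is $SL_2$-invariant. Throughout this section we keep only the $SL_2$-invariant part of depth six of each complex. Until \S\ref{sec:exc}, $\g$ is classical of rank at least two, and $P_3$ is a nonzero multiple of $\tr b(0)^3$.

\subsection{The obstruction class}
A cochain of ghost number one and of degree two in $(b,\eta)$ contains two derivatives, and one of them must fall on each of the ghost and a second factor. So it is obtained from an invariant trilinear form $\tau$ on $\gt$ by applying $\{\cdot,\cdot\}$ to the first two slots.

There are at most three such cochains without $\eta$. They come from the Cartan $3$-form, from the symmetric cubic form if $\g$ has one, and from $(\{t,b\},b)$. The first is a nonzero multiple of $Q_0(\del_1b,\del_2b)$. The images of the other two under $Q_0$ correspond to the tensors $\tr(x^2[b_1,b_2])$ and $y\,([x,b_1],b_2)$, which are linearly independent. Therefore
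\begin{equation}\label{van}
E_2^{1,2}(\cK^\circ)=0,\qquad E_2^{1,2}(\cK(\g,k\tr x^3))=0 .
\end{equation}
The space $E_2^{1,2}(\cK)$ is spanned by
\[
\xi_1=(\{c,\eta\},b),\qquad \xi_2=(\{c,b\})\,\eta,\qquad \xi_3=\{t,\eta\}\,\eta ,
\]
where $(\{c,b\})=(\del_1c,\del_2b)-(\del_2c,\del_1b)$.

Theorem \ref{main} gives $d_2P_3=0$ in $\cK^\circ$ for $k\neq\pm n$. The differential is polynomial in $k$, so this holds for all $k$. By \eqref{van}, the next obstruction is a well-defined class
\[
\mathsf o:=d_3P_3\in E_2^{3,1}(\cK^\circ).
\]
It is independent of $\mu$ and polynomial in $k$.

We claim that $\mathsf o\neq0$. Otherwise $P_3$ extends to an element of $\cK^\circ$ of degree three whose differential has ghost number at least four. Its part of order three has the form $P_3+a\,(\{t,b\},b)$ plus a polynomial in $t$. By Lemma \ref{ab}(ii), this part is killed by $Q_0+\delta_t$ in ghost numbers at most three. Since $\delta_tP_3\neq0$, we must have $a\neq0$. But $\delta_t(\{t,b\},b)$ is nonzero and has ghost number three: its part involving first derivatives of $b$ is a nonzero multiple of $\del_1t\,\del_2t\,(\{c,b\})$. This proves the claim.

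\subsection{Classical types}
If $P_3\in\fz(\gt,\theta_{k,\mu})$, then $\mathsf o$ lies in the span of the $d_2\xi_i$. Use Lemma \ref{ab}(iii) and keep the terms without $\eta$. We get
\begin{equation}\label{obs}
\mathsf o=a_1\,(\{c,S+\mu\,\del_1t\,\del_2t\},b)+a_2\,(\{c,b\})\,(S+\mu\,\del_1t\,\del_2t),
\end{equation}
where $(a_1,a_2)\neq(0,0)$. Consider the four classes obtained by separating the terms in $S$ from the terms in $t$. They are linearly independent, as one sees by restricting to a Cartan subalgebra, where $Q_0=0$. The terms in $S$ remain nonzero there because the rank is at least two. So \eqref{obs} holds for at most one value of $\mu$. For $k\neq\pm n$ it holds for $\mu=\mu_c$, by Theorem \ref{main}. This proves part (i).

Now set $t=0$. By \eqref{van}, the obstruction $d_3P_3$ for $\g$ itself is
\[
\mathsf o|_{t=0}=a_1(\{c,S\},b)+a_2(\{c,b\})S .
\]
It is nonzero for $k\neq\pm n$. This proves the ``only if'' statement of part (ii) for classical $\g$; here $\fso_6$ is treated as $\fsl_4$.

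It remains to treat $\fsl_n$ at $k=\pm n$. The automorphism $x\mapsto-x^{\mathsf T}$ exchanges the two levels, so take $k=-n$. By \eqref{obs}, each $a_i\mu_c$ is a polynomial in $k$. Hence each $a_i$ is divisible by $k^2-n^2$, and $\mathsf o|_{t=0}$ vanishes at $k=-n$.

The last obstruction is $d_4P_3$, which lies in a quotient of $E_2^{4,0}$. For large $n$, Lemma \ref{stable} shows that this space is spanned by $\{S,S\}$, which is zero since $S$ is even. So $P_3$ is central for large $n$. To descend, put $y=0$ and $k=-n$ in \eqref{shifted}. Then $\lambda_1=0$ and $k_1=-n_1$, so the shifted level is $-n_1\tr x_1^3$ plus a function of $(x_2,s)$. As before, Proposition \ref{HC} gives $P_3\in\fz(\fsl_{n_1},-n_1\tr x^3)$ for every $n_1$.

\subsection{Exceptional types}\label{sec:exc}
Let $\g$ be of type $E_6$, $E_7$, $E_8$ or $F_4$. The only level is zero. Choose a Levi subalgebra $\g'\oplus\CC\zeta$, with $\g'=\fso_{10}$, $\fso_{12}$, $\fso_{14}$ or $\fso_7$ respectively and with $\zeta$ positive on $\fn$. The shifted level at $x+s\zeta$ is
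\[
3s\tr_\fn\bigl(\ad\zeta\,(\ad x)^2\bigr)+s^3\tr_\fn(\ad\zeta)^3 .
\]
The first trace is a positive multiple of $q(x)$, and the second is positive. After rescaling $s$, this is $\theta_{0,\mu}$ with $\mu>0$, whereas $\mu_c<0$. The vector $P_3$ restricts to a nonzero multiple of the corresponding vector for $\g'$. By Proposition \ref{HC} and part (i), it is not central. \qed

\appendix
\section{The anomaly of a linear system}

The following is a version of the local Riemann--Roch theorem of \cite{FHK}, for the explicit cocycle \eqref{anom}. We follow their use of symmetry to reduce it to one number.

\begin{lem}\label{RR}
The residue can be normalized so that, for every reductive $\fl$ and every finite-dimensional representation $R$, the cocycle $\alpha_R+\varphi_{\tr_Rx^3}$ is the coboundary of a cochain of depth zero.
\end{lem}

\begin{proof}
In the linear case, \eqref{tree} gives $Q\gamma=-J\gamma$ with $J=p\,c\,(1+hc)^{-1}i$. So $\alpha_R$ is, up to sign, the supertrace of the product of the two off-diagonal blocks of $J$. Both $\alpha_R$ and $\varphi_{\tr_Rx^3}$ are thus obtained by combining the trace on $R$ with cyclic cochains of $A$ that do not depend on $(\fl,R)$. Taking $\fl=\mathfrak{gl}(R)$ with $\dim R$ large shows that these are cyclic cocycles of degree one. They are invariant under the diagonal torus $T\subset GL_2$. It suffices to show that their classes are nonzero and lie in a one-dimensional space.

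Since $\mathbb A^2\setminus\{0\}$ is open in $\mathbb A^2$, we have $A\ox^{\mathbf L}_\cO A\simeq A$. Hence
\[
HH_\bullet(A)=HH_\bullet(\cO,A)=H\ox\Lambda[dz_1,dz_2].
\]
The $T$-invariant part has the basis $1$ and $\omega\,dz_1dz_2$, in homological degrees $0$ and $1$. By Connes' spectral sequence, $HC_1(A)^T$ is spanned by the image of the second class, which is represented by $\omega\ox(z_1\ox z_2-z_2\ox z_1)$.

Evaluating on this cycle amounts to taking $\fl=R=\CC$ and the arguments $\omega,z_1,z_2$. For $\varphi$ the value is $\pm\Res(\omega\,dz_1dz_2)\neq0$. For $\alpha$, degrees force the block $H_+\to H_-$ to be multiplication by $\omega$, which kills $\fm$. In $A$ we have $z_1\omega=-dz_2^*$ and $z_2\omega=dz_1^*$, so that $h(z_1\omega)=-z_2^*$ and $h(z_2\omega)=z_1^*$. The value of $\alpha$ is therefore
\[
\pm\,p\bigl(z_1h(z_2\omega)-z_2h(z_1\omega)\bigr)=\pm\,p(z_1z_1^*+z_2z_2^*)=\pm1 .
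\]
The two classes are nonzero and proportional, as required.
\end{proof}

\end{document}
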